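\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{Recurrence of critical affine recursions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recursion $X_n=A_nX_{n-1}+B_n$ in $\R^d$ with i.i.d.\ coefficients, invertible matrices $A_n$ and zero top Lyapunov exponent. The matrices need not act irreducibly. Under a moment condition and two non-degeneracy conditions we answer the question: when is this chain recurrent? It is recurrent if and only if a Brownian last passage process, determined by the matrices, needs an infinite mean time to reach level one. In the plane this amounts to explicit inequalities between covariances. The borderline case is settled by a bound on the entropic repulsion for products of random matrices conditioned to stay bounded.
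\end{abstract}
\maketitle

\section{Introduction, main results and discussion}
This paper deals with the Markov chain on $\R^d$ given by
$$
X_n=g_nX_{n-1}=A_nX_{n-1}+B_n,\quad n\ge1,
$$
where $g_n=(A_n,B_n)$ are independent invertible affine maps with a common law $\mu$. We call the chain {\it recurrent} if there is $R$ such that $\liminf|X_n|\le R$ a.s.\ for every starting point. We call it {\it transient} if $|X_n|\to\infty$ a.s.\ for every starting point. Throughout,
\begin{equation}\label{eq:moment}
\E\left(\|A_1\|+\|A_1^{-1}\|+|B_1|\right)^\delta<\infty\quad\text{for some }\delta>0.
\end{equation}
If the top Lyapunov exponent is negative then the chain has a stationary law, see Bougerol and Picard~\cite{BP92}. We are interested in the {\it critical} case
\begin{equation}\label{eq:critical}
\lim_{n\to\infty}\frac1n\E\log\|A_1\cdots A_n\|=0.
\end{equation}

For positive non-constant scalars $A_n$, recurrence in the critical case was proved by Babillot, Bougerol and \'Elie~\cite{BBE97}. Brofferio, Peign\'e and Pham~\cite{BPP21} extended this to a class of positive matrices. The most general results known to us are due to Aoun, Brofferio and Peign\'e~\cite{ABP24}. They prove recurrence for similarities, for matrices of rank one, for a class of non-negative matrices, and for strongly irreducible proximal groups. In all these cases $\log\|A_1\cdots A_n\|$ behaves like a single centred random walk. In general several such walks compete, and recurrence may fail. Our aim is a necessary and sufficient condition.

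We identify the map $(A,B)$ with the matrix $\left(\begin{smallmatrix}A&B\\0&1\end{smallmatrix}\right)$. The Zariski closure $G$ of the semigroup generated by the support of $\mu$ is a group. Its Zariski identity component $G^0$ has finite index. If $G\ne G^0$, we observe the chain only at the times when $g_n\cdots g_1\in G^0$. This gives a recursion of the same kind and does not affect recurrence, see Lemma~\ref{lem:reduction}. All the objects below refer to that recursion, so we assume that $G=G^0$.

Let $\cA$ be the algebra spanned by the linear parts of the elements of $G$. By the Wedderburn--Malcev theorem,
$$
\cA=\cS_1\oplus\dots\oplus\cS_r\oplus J,
$$
where $J$ is the radical, $J^d=0$, and the $\cS_i$ are simple algebras with units $e_i$ satisfying $e_ie_j=0$ for $i\neq j$. The simple modules $V_i$ of the $\cS_i$ are the pairwise non-isomorphic composition factors of $\R^d$. Write $a^{(i)}$ for the $\cS_i$-component of $a\in\cA$, and measure it by its operator norm on $V_i$. We impose two non-degeneracy conditions:
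\begin{itemize}
\item[(I)] $G^0$ leaves no proper affine subspace of $\R^d$ invariant;
\item[(N)] $G^0$ preserves a Euclidean norm on none of the spaces $V_i$.
\end{itemize}
For $d=1$ they say that there is no common fixed point and that $|A_1|$ is not identically one.

Set
$$
\Pi(s,t)=A_{s+1}\cdots A_t,\quad S_i(s,t)=\log\|\Pi(s,t)^{(i)}\|,\quad \gamma_i=\lim_{n\to\infty}\frac{\E S_i(0,n)}n .
$$
Condition \eqref{eq:critical} means that $\max_i\gamma_i=0$. Let $\cC=\{i:\gamma_i=0\}$ be the set of {\it critical} indices, and put $S=(S_i)_{i\in\cC}$. By Lemma~\ref{lem:additive} the limit
$$
\Sigma=\lim_{n\to\infty}\frac1n{\rm Cov}\,S(0,n)
$$
exists and has positive diagonal entries. Let $W$ be a centred Brownian motion in $\R^\cC$ with covariance matrix $\Sigma$.

A {\it chain} is a sequence $(i_1,\dots,i_m)$ of critical indices such that $m\le d$ and
$$
e_{i_1}\cA\, e_{i_2}\cA\cdots\cA\, e_{i_m}\ne0 .
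$$
Single critical indices are chains, and so are subsequences of chains. Define the {\it associated last passage process}
$$
L(s,t)=\max\sum_{j=1}^m\bigl(W_{i_j}(t_j)-W_{i_j}(t_{j-1})\bigr),\qquad L(t)=L(0,t),
$$
where the maximum is over all chains and all $s=t_0\le t_1\le\dots\le t_m=t$. Finally, let
$$
\tau=\inf\{t:L(t)>1\}.
$$

\begin{theorem}\label{thm:main}
Assume \eqref{eq:moment}, \eqref{eq:critical}, {\rm(I)} and {\rm(N)}. Either there is $\theta\in[1/2,\infty)$ such that
$$
ct^{-\theta}\le\P(\tau\ge t)\le Ct^{-\theta},\quad t\ge1,
$$
or the tail of $\tau$ is exponentially small, in which case we put $\theta=\infty$. The chain $X_n$ is recurrent if $\theta\le1$ and transient if $\theta>1$. Equivalently, it is recurrent if and only if $\E\tau=\infty$.
\end{theorem}

If $G$ acts completely reducibly on $\R^d$ then $J=0$ and $L=\max_iW_i$. In this case $\tau$ is the exit time of $W$ from a shifted orthant, and $2\theta$ is the usual exponent of the corresponding cone, see \cite{BS97}. For example, let $A_1={\rm diag}(e^{\eta_1-\eta_0},\dots,e^{\eta_d-\eta_0})$ with i.i.d.\ bounded non-constant $\eta_j$. Then $\tau$ is the time at which $d$ Brownian pursuers capture a Brownian prey. Its mean is infinite exactly for $d\le3$, see \cite{BG91,RT09}. So this recursion is recurrent if and only if $d\le3$.

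For a small number of critical factors the criterion takes an elementary form.

\begin{theorem}\label{thm:explicit}
Let the assumptions of Theorem~\ref{thm:main} hold.
\begin{itemize}
\item[(a)] If $\cC$ has one element then $X_n$ is recurrent.
\item[(b)] If $\cC=\{1,2\}$ and neither $(1,2)$ nor $(2,1)$ is a chain, then $X_n$ is recurrent if and only if $\Sigma_{12}\ge0$.
\item[(c)] If $\cC=\{1,2\}$, $(1,2)$ is a chain and $(2,1)$ is not, then $X_n$ is recurrent if and only if $2\Sigma_{12}\ge\Sigma_{22}$.
\end{itemize}
\end{theorem}

For $d=2$ this list is exhaustive, up to relabelling. In terms of the original matrices it gives the following.

\begin{corollary}\label{cor:plane}
Let $A_1=\left(\begin{smallmatrix}a_1&c\\0&a_2\end{smallmatrix}\right)$, where the variables $Y_i=\log|a_i|$ are centred and non-constant. Assume \eqref{eq:moment} and {\rm(I)}. If the matrices in the support are simultaneously diagonalizable, then $X_n$ is recurrent if and only if $\E[Y_1Y_2]\ge0$. Otherwise it is recurrent if and only if $2\E[Y_1Y_2]\ge\E[Y_2^2]$.
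\end{corollary}

Thus two independent critical coordinates form a recurrent chain, while an arbitrarily small non-removable entry $c$ makes it transient.

The closest precursor of Theorem~\ref{thm:explicit}(b) is the work of Peign\'e and Woess~\cite{PW21}. They found the same sign condition for the two-dimensional Lindley process, which is a max-plus analogue of the diagonal recursion. We do not treat singular matrices or moments weaker than \eqref{eq:moment}, so Theorem~\ref{thm:main} does not contain all the results of \cite{BBE97,BPP21,ABP24}. We also leave aside the isometric factors excluded by (N). They include ordinary random walks, for which the answer depends on the law of $B_1$.

Our approach to recurrence comes from the paper of Elizarov and Wachtel~\cite{EW25}; see also Arapov~\cite{A26}. There the probability that two branching populations co-exist is written through exponential functionals of a planar random walk. It has the same order as the probability of staying in a quadrant, because the conditioned walk is repelled from the boundary fast enough to keep these functionals bounded. Here the exponential functional is $\sum_k\|\Pi(0,k)\||B_{k+1}|$, the quadrant is replaced by the event $\{\tau\ge n\}$, and the repulsion bound is Proposition~\ref{prop:repulsion}. This bound loses only a constant factor, which is essential when $\theta=1$. In case (b) our $\theta$ is the exponent $\pi/(2\arccos(-\varrho))$ of \cite{EW25}, with $\varrho$ the correlation of $W_1$ and $W_2$. For transience the main task is to rule out cancellations, since neither positivity nor a density is assumed.

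Several other ideas are borrowed. Brownian coupling for walks in cones goes back to Denisov and Wachtel~\cite{DW15}. Moving a boundary by a Cameron--Martin shift is a classical device, see the survey \cite{AS15}. The link between triangular matrices and last passage times appears in Bougerol and Jeulin~\cite{BJ02}. Lemma~\ref{lem:escape} combines Furstenberg's argument with subspaces of maximal mass~\cite{F63} and the escape from subvarieties of Eskin, Mozes and Oh~\cite{EMO05}.

\section{Associated Brownian motion and entropic repulsion.}
The letters $c,C$ denote positive constants which may depend on $\mu$ and change from line to line. The goal of this section is the following estimate.

\begin{proposition}\label{prop:repulsion}
If $\theta<\infty$ then there are $R$ and $c>0$ such that
$$
\P\left(\|\Pi(0,k)\|(1+|B_{k+1}|)\le\frac R{(k+1)^2}\ \text{ for all }0\le k<n\right)\ge cn^{-\theta},\quad n\ge1.
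$$
\end{proposition}

\subsection{Coupling of the matrix products.}
Since $G$ is connected, it acts strongly irreducibly on each $V_i$. We use three results of Benoist and Quint.

First, there are an integer $m\geq1$ and a proximal strongly irreducible subquotient $\rho$ of $\wedge^mV_i$ such that $\|\rho(g)\|/\|A^{(i)}\|^m$ is bounded away from $0$ and $\infty$ on the semigroup generated by the support of $\mu$, see \cite[Lemma~4.36]{BQbook}.

Second, for such $\rho$ there are $c,l_0>0$ such that
\begin{equation}\label{eq:BQ}
\P\bigl(|f(\rho(g_1\cdots g_n)v)|\le e^{-l}\|f\|\,|\rho(g_1\cdots g_n)v|\bigr)\le e^{-cl},\quad n\ge l\ge l_0,
\end{equation}
for all non-zero vectors $v$ and linear forms $f$, see \cite[Lemma~14.11]{BQbook}.

Third, if that semigroup has an unbounded image in ${\rm PGL}(V_i)$, then $S_i(0,n)$ obeys a central limit theorem with positive variance, see \cite[Theorem~1.1]{BQ16}.

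\begin{lemma}\label{lem:additive}
\begin{itemize}
\item[(a)] The defects $\zeta=S_i(s,u)+S_i(u,t)-S_i(s,t)\ge0$ satisfy $\P(\zeta>x)\le Ce^{-cx}$, uniformly in $i$ and in $s\le u\le t$.
\item[(b)] $\|S_i(0,n)-n\gamma_i\|_{L^q}\le C_q\sqrt n$ for all $i$ and $q\ge2$.
\item[(c)] The matrix $\Sigma$ exists and $\Sigma_{ii}>0$ for $i\in\cC$. There is $\kappa\in(0,1/2)$ such that, for $N$ a power of two, the Prokhorov distance between the laws of $S(0,N)/\sqrt N$ and $W(1)$ is at most $CN^{-\kappa}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) It suffices to consider the defect of $\log\|\rho\|$. Condition on the matrix $P=\rho(g_{s+1}\cdots g_u)$, and choose a unit form $f$ with $|Pw|\ge\|P\||f(w)|$ for all $w$. Applying \eqref{eq:BQ} to the vectors $v$ of a basis, we see that the defect exceeds $l+C$ with probability at most $Ce^{-cl}$, provided that $l\le t-u$. This proves the claim for $x\le C_1(t-u)$, with any fixed $C_1$. The defect is also at most $\sum_{u<k\le t}\log(\|\rho(g_k)\|\|\rho(g_k)^{-1}\|)$. For large $C_1$, Chernoff's inequality covers the range $x>C_1(t-u)$.

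(b) By (a), the sequence $\E S_i(0,n)$ is additive up to a bounded error. Hence $|\E S_i(0,n)-n\gamma_i|\le C$. Let a bar denote centring. Split $[0,kb]$ into $k$ blocks of length $b$, and merge neighbouring blocks in pairs until one block remains. Round number $l$ produces at most $2^{1-l}k$ defects, and these are independent. The Marcinkiewicz--Zygmund inequality, applied in each round, gives
\begin{equation}\label{eq:tree}
\Bigl\|\bar S_i(0,kb)-\sum_{j=1}^k\bar S_i((j-1)b,jb)\Bigr\|_{L^q}\le C_q\sqrt k .
\end{equation}
Taking $b=1$, we get (b).

(c) Put $\Sigma_b=b^{-1}{\rm Cov}\,S(0,b)$. By (b) and \eqref{eq:tree}, $\|\Sigma_{kb}-\Sigma_b\|\le Cb^{-1/2}$ for all $k$ and $b$. Comparing $\Sigma_b$ and $\Sigma_{b'}$ with $\Sigma_{bb'}$, we find that $\Sigma$ exists and $\|\Sigma_b-\Sigma\|\le Cb^{-1/2}$.

Let $i\in\cC$. If the image of the semigroup in ${\rm PGL}(V_i)$ is unbounded, then $\Sigma_{ii}>0$ by the third result above. Otherwise the semigroup acts on $V_i$ by similarities of some Euclidean norm, and $S_i$ is a centred random walk up to a bounded error. This walk is non-degenerate by (N).

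By Yurinskii's theorem~\cite{Y77}, a sum of independent centred vectors is within Prokhorov distance $Cz^{1/5}$ of the Gaussian law with the same covariance. Here $z$ is the sum of the third absolute moments, and $C$ depends only on the dimension. Let $b$ be a power of two of order $\sqrt N$ and $k=N/b$. We apply the theorem to the $k$ centred blocks divided by $\sqrt N$, for which $z\le Ck^{-1/2}$. It remains to use \eqref{eq:tree} and the bound $\|\Sigma_b^{1/2}-\Sigma^{1/2}\|\le Cb^{-1/4}$.
\end{proof}

Suppose that the maps $g_n$ and the process $W$ are defined on one probability space. For an interval $I$ with integer endpoints, let $\Delta(I)$ be the smallest number $\Delta\ge1$ such that
\begin{align}
|S_j(s,t)-W_j(t)+W_j(s)|&\le\Delta,\quad j\in\cC,\label{eq:c1}\\
S_i(s,t)-W_j(t)+W_j(s)&\le\Delta,\quad i\notin\cC,\ j\in\cC,\label{eq:c2}\\
\log(1+\|A_t\|+|B_t|)+|W(t)-W(t-1)|&\le\Delta\label{eq:c3}
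\end{align}
for all integers $s<t$ in $I$.

\begin{lemma}\label{lem:coupling}
There is $\eps\in(0,1/2)$ such that, for every power of two $n$, some coupling satisfies
$\P(\Delta([0,n])>n^{1/2-\eps})\le Cn^{-\eps}$.
\end{lemma}
\begin{proof}
Put $\eta=\kappa/4$. Split $[0,n]$ into $M$ pieces of length $N$, where $M$ is a power of two of order $n^\eta$. By Lemma~\ref{lem:additive}(c) and Strassen's theorem, we can couple the pieces independently so that the following holds with probability at least $1-CMN^{-\kappa}\ge1-Cn^{-\kappa/2}$: on each piece, $S$ differs from the increment of $W$ by at most $CN^{1/2-\kappa}$.

We now use Lemma~\ref{lem:additive}(a), part (b) with a large $q$, and a union bound. With probability $1-O(1/n)$, all defects in $[0,n]$ and the left hand sides of \eqref{eq:c3} are at most $\log^2n$, and
$$
|S_i(s,t)-\gamma_i(t-s)|+|W(t)-W(s)|\le n^{\eta/4}\sqrt{t-s}
$$
for all $i$ and all integers $0\le s<t\le n$. The last bound shows that the left hand side of \eqref{eq:c2} is at most $Cn^{\eta/2}$. Cutting $[s,t]$ at the multiples of $N$, we bound the left hand side of \eqref{eq:c1} by
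$$
CMN^{1/2-\kappa}+CM\log^2n+Cn^{\eta/4}\sqrt N\le Cn^{1/2-\eta/4}.
$$
So one can take $\eps=\eta/5$.
\end{proof}

\begin{lemma}\label{lem:norm}
If $[0,n+1]$ is covered by consecutive intervals $I_0,\dots,I_l$, then
$$
\log\bigl(\|\Pi(0,n)\|(1+|B_{n+1}|)\bigr)\le L(n)+C\sum_{j=0}^l\Delta(I_j)+C\log(n+2).
$$
\end{lemma}
\begin{proof}
The functions $S_i$ are subadditive. Therefore \eqref{eq:c2}, \eqref{eq:c3} and the upper bound in \eqref{eq:c1} hold on $[0,n+1]$ with $\Delta=\sum_j\Delta(I_j)$.

Write $A_t=\sum_iA_t^{(i)}+N_t$ with $N_t\in J$, and expand the product. Since $J^d=0$, the matrix $\Pi(0,n)$ is a sum of at most $C(n+1)^d$ terms
$$
\Pi(0,t_1-1)^{(i_1)}N_{t_1}\Pi(t_1,t_2-1)^{(i_2)}\cdots N_{t_{m-1}}\Pi(t_{m-1},n)^{(i_m)},\quad m\le d.
$$
If such a term is non-zero, then its critical indices form a chain, unless there are none. Assign every time stretch with a non-critical index, and every step $t_j$, to the last critical index before it. If there is no such index, use the first critical index after it, or an arbitrary one if the term has none. By \eqref{eq:c1}--\eqref{eq:c3}, the logarithm of the norm of the term is at most $L(n)+C\Delta$. The factor $1+|B_{n+1}|$ is controlled by \eqref{eq:c3}.
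\end{proof}

\subsection{Estimates for the last passage process.}
Set
$$
K_t=\{\tau\ge t\},\quad F(t)=\P(K_t),\quad D(s,t)=\max_{s\le u\le t}|W(u)-W(s)|,
$$
and $D(t)=D(0,t)$. By scaling, $\P(\max_{s\le t}L(s)\le a)=F(t/a^2)$. For $s\le t$,
\begin{equation}\label{eq:L}
\begin{gathered}
L(t)\le L(s)+L(s,t),\qquad L(s,t)\le L(t)+D(s),\\
\max_iW_i(t)\le L(t)\le2dD(t).
\end{gathered}
\end{equation}
The first inequality follows by cutting a path at time $s$. The second follows by extending the first piece of a path back to time zero.

\begin{lemma}\label{lem:power}
If the range of $\Sigma$ contains a vector $v$ with $\min_iv_i\ge1$, then there is $\theta\in[1/2,\infty)$ such that $ct^{-\theta}\le F(t)\le Ct^{-\theta}$ for $t\ge1$. Otherwise $F(t)\le Ce^{-ct}$.
\end{lemma}
\begin{proof}
If there is no such $v$ then, by separation, $\sum_i\lambda_iW_i\equiv0$ for some non-zero vector $\lambda$ with non-negative entries. On $K_t$ all coordinates of $W$ stay below one. Hence a coordinate with $\lambda_i>0$ stays in a fixed bounded interval. Since $\Sigma_{ii}>0$, this has exponentially small probability.

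Now let $v=\Sigma w$ be as in the statement. Let $\psi$ be smooth and increasing with $\psi(0)=0$. Adding $v\psi$ to $W$ increases $L(s)$ by at least $\psi(s)$. The Cameron--Martin formula and Jensen's inequality give
\begin{multline}\label{eq:CM}
\P\bigl(L(s)\le1-\psi(s)\text{ for all }s\le t\bigr)\\
\ge\E\left[\exp\left\{\int_0^t\psi'\,d\langle w,W\rangle-\frac{\langle w,v\rangle}2\int_0^t(\psi')^2\right\};K_t\right]\\
\ge F(t)\exp\left\{-C\,\E\left[\Bigl|\int_0^t\psi'\,dW\Bigr|\,\Big|\,K_t\right]-C\int_0^t(\psi')^2\right\}.
\end{multline}
Taking $t=1$ and $\psi(s)=2s$, we see that $c_0=\P(K_1,L(1)\le-1)$ is positive. By \eqref{eq:L} and scaling, $F(4t)\ge c_0F(t)$ for all $t>0$. So, for some $\beta>0$,
\begin{equation}\label{eq:doubling}
F(t/a^2)\le Ca^\beta F(t),\quad a\ge1,\ t>0.
\end{equation}

Let $s_j=2^{-j}t$. Then $D(t)\le\sum_{j\ge1}D(s_j,2s_j)$. By independence of the increments and \eqref{eq:doubling},
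$$
\E[D(s_j,2s_j)^q;K_t]\le C_qs_j^{q/2}F(s_j)\le C_qt^{q/2}2^{-j(q-\beta)/2}F(t).
$$
Minkowski's inequality now yields, first for $q>\max\{\beta,1\}$ and then for all $q>0$,
\begin{equation}\label{eq:moments}
\E[D(t)^q\mid K_t]\le C_qt^{q/2}.
\end{equation}

Let $1\le s\le t$, and let $\mathcal F_s$ be any $\sigma$-field which contains the path up to time $s$ and is independent of the later increments. We claim that
\begin{equation}\label{eq:cond}
\P(K_t\mid\mathcal F_s)\le C\,{\rm 1}_{K_s}\left(1+\frac{D(s)}{\sqrt s}\right)^\beta F(t/s).
\end{equation}
This is trivial for $t\le2s$. For $t>2s$, the second inequality in \eqref{eq:L} bounds the left hand side by ${\rm 1}_{K_s}F((t-s)/(1+D(s))^2)$, and \eqref{eq:doubling} applies. From \eqref{eq:moments} and \eqref{eq:cond} we get $F(t)\le CF(s)F(t/s)$.

For the converse, apply \eqref{eq:CM} on $[0,s]$ with $\psi(u)=2u/\sqrt s$. In view of \eqref{eq:moments},
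$$
\P(K_s,\,L(s)\le1-2\sqrt s)\ge cF(s).
$$
The first inequality in \eqref{eq:L} then gives $F(t)\ge cF(s)F(t/s)$.

Thus $x\mapsto\log F(e^x)$ is locally bounded on $[0,\infty)$ and additive up to a bounded error. It is therefore within a bounded distance of a linear function $-\theta x$. Since $L\ge W_i$, we have $\theta\ge1/2$.
\end{proof}

\begin{lemma}\label{lem:BM-repulsion}
Let $\theta<\infty$ and $t\ge1$.
\begin{itemize}
\item[(a)] For every $\alpha\in(0,1/2)$,
$$
\P\bigl(L(s)\le2-(1+s)^\alpha\text{ for all }s\le t\bigr)\ge c_\alpha F(t).
$$
\item[(b)] Let $I=[0,1]$, or let $I=[s,2s]$ with $1\le s\le t/2$. Suppose that an event $E$ and the increments of $W$ on $I$ are jointly independent of the increments outside $I$. Then $\P(E\cap K_t)\le C\P(E)^{1/2}F(t)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:moments}, \eqref{eq:cond} and Lemma~\ref{lem:power}, $\E[D(s)\mid K_t]\le C\sqrt{1+s}$ for all $s\le t$. Take $\psi(s)=(1+s)^\alpha-1$. Then $\int_0^\infty(\psi')^2<\infty$. Integration by parts gives
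$$
\E\left[\Bigl|\int_0^t\psi'\,dW\Bigr|\,\Big|\,K_t\right]\le C+C\int_0^\infty(1+s)^{\alpha-3/2}\,ds<\infty .
$$
So (a) follows from \eqref{eq:CM}.

For $I=[s,2s]$ we apply \eqref{eq:cond} at time $2s$ and use $D(2s)\le D(s)+D(s,2s)$. This bounds $\P(E\cap K_t)$ by
$$
C\,\E\left[\left(1+\frac{D(s)}{\sqrt s}\right)^\beta;K_s\right]\E\left[\left(1+\frac{D(s,2s)}{\sqrt s}\right)^\beta;E\right]F\left(\frac t{2s}\right).
$$
Now (b) follows from \eqref{eq:moments}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:power}. For $I=[0,1]$ apply \eqref{eq:cond} at time $1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:repulsion}.}
By monotonicity we may assume that $n=2^N$. Use independent couplings from Lemma~\ref{lem:coupling} on the intervals $I_0=[0,1]$ and $I_j=[2^{j-1},2^j]$, $j\ge1$. For $a\ge1$ put
$$
U_j=\{\Delta(I_j)>a2^{j(1/2-\eps)}\}.
$$
By dominated convergence, $\sum_j\P(U_j)^{1/2}\to0$ as $a\to\infty$.

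Let $\alpha=(1-\eps)/2$. The event in Lemma~\ref{lem:BM-repulsion}(a) with $t=n$ is contained in $K_n$. By part (b) of that lemma we can fix $a$, independently of $n$, so that with probability at least $c_\alpha F(n)/2$ this event occurs and none of $U_0,\dots,U_N$ does. In that case Lemma~\ref{lem:norm} gives, for all $k<n$,
$$
\log\bigl(\|\Pi(0,k)\|(1+|B_{k+1}|)\bigr)\le C-(k+1)^\alpha+Ca(k+1)^{1/2-\eps}.
$$
Since $\alpha>1/2-\eps$, the right hand side is at most $\log R-2\log(k+1)$ for a suitable $R$.\qed

\section{Proof of Theorem~\ref{thm:main}.}
The statement on the tail of $\tau$ is Lemma~\ref{lem:power}. We next justify the reduction made in the introduction.

\begin{lemma}\label{lem:reduction}
Let $G$ be arbitrary, and let $\nu$ be the first $n\ge1$ with $g_n\cdots g_1\in G^0$. The law of $g_\nu\cdots g_1$ satisfies \eqref{eq:moment} and \eqref{eq:critical}, and its support generates a Zariski dense subsemigroup of $G^0$. If the corresponding recursion is recurrent, or transient, then so is $X_n$.
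\end{lemma}
\begin{proof}
The time $\nu$ is a return time of a random walk on the finite group $G/G^0$, so it has an exponential tail. This gives \eqref{eq:moment}, with a smaller $\delta$, by the Cauchy--Schwarz inequality. The Lyapunov exponent is multiplied by $\E\nu$. Every product of elements of the support that lies in $G^0$ splits into first-return products, and this gives the density.

Recurrence obviously passes to $X_n$. From every coset the walk reaches $G^0$, with probability bounded from below, in a bounded number of steps with bounded coefficients. Suppose that $X_n$ visits a ball infinitely often. By the conditional Borel--Cantelli lemma, the observed chain then a.s.\ visits a larger ball infinitely often. So transience passes to $X_n$ as well.
\end{proof}

\subsection{Recurrence for $\theta\le1$.}
With $R$ from Proposition~\ref{prop:repulsion}, set
$$
E_n=\left\{\|A_n\cdots A_{k+1}\|(1+|B_k|)\le\frac R{(n-k+1)^2}\ \text{ for all }1\le k\le n\right\}.
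$$
Reversing the order of the maps, we get $\P(E_n)\ge cn^{-\theta}$. Hence $\sum_n\P(E_n)=\infty$.

For $m<n$, the conditions with $k>m$ form a copy of $E_{n-m}$ that is independent of $E_m$. Therefore $\P(E_m\cap E_n)\le\P(E_m)\P(E_{n-m})$, and $Z=\sum_{m\le n}{\rm 1}_{E_m}$ satisfies $\E Z^2\le\E Z+2(\E Z)^2$. By the Kochen--Stone lemma~\cite{KS64}, $\P(E_n\text{ i.o.})\ge1/2$.

If $X_0=x$, then on $E_n$ we have
$$
|X_n|\le Rn^{-2}|A_1x|+R\sum_{k\ge1}k^{-2}.
$$
Thus $\P_x(\liminf|X_n|\le2R)\ge1/2$ for every $x$. By the Markov property and L\'evy's zero-one law, this probability equals one.

\subsection{Lower bounds for the chain.}
In the rest of this section we replace $\mu$ by $(\mu+\delta_{\rm id})/2$. This only delays the chain. It preserves our assumptions and halves $\Sigma$, so it does not change $\theta$.

Let $\cB$ be the algebra spanned by the $(d+1)\times(d+1)$ matrices of $G$. We claim that
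\begin{equation}\label{eq:B}
\cB=\left\{\begin{pmatrix}a&w\\0&t\end{pmatrix}:\ a\in\cA,\ w\in\R^d,\ t\in\R\right\}.
\end{equation}
By (N), no $V_i$ is the trivial representation. So some element of $\cB$ acts as zero on every $V_i$ and as the identity on $\R^{d+1}/\R^d$. Its $d$-th power has the form $\left(\begin{smallmatrix}0&z\\0&1\end{smallmatrix}\right)$. Hence $\cB$ contains $\left(\begin{smallmatrix}0&gz\\0&1\end{smallmatrix}\right)$ for all $g\in G$. By (I), the affine hull of $Gz$ is $\R^d$, and \eqref{eq:B} follows.

\begin{lemma}\label{lem:escape}
For every $\delta>0$ there are $b\ge1$ and $\eta>0$ such that
$$
\P\bigl(|f(g_1\cdots g_b)|\le\eta\|f\|\bigr)\le\delta
$$
for all non-zero linear forms $f$ on $\cB$.
\end{lemma}
\begin{proof}
For a linear subspace $U\subset\cB$ put $p_b(U)=\P(g_1\cdots g_b\in U)$. It suffices to show that $p_b(U)\to0$ uniformly in proper subspaces $U$. The number $\eta$ is then provided by compactness of the unit sphere of forms.

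Since
\begin{equation}\label{eq:pb}
p_{m+b}(U)=\E\,p_b\bigl((g_1\cdots g_m)^{-1}U\bigr),
\end{equation}
the supremum of $p_b$ over the subspaces of dimension $q$ decreases to a limit $\alpha_q$, and $\alpha_0=0$. Suppose that $\alpha_q>0$ for some $q<\dim\cB$, and take the smallest such $q$. Distinct subspaces of dimension $q$ meet in a smaller dimension. So, for large $b$, at most $k=\lceil2/\alpha_q\rceil$ of them have $p_b(U)\ge\alpha_q/2$.

Fix $m$, and choose subspaces $U_b$ of dimension $q$ with $p_{m+b}(U_b)\to\alpha_q$. By \eqref{eq:pb}, the subspace $(g_1\cdots g_m)^{-1}U_b$ is one of those $k$ subspaces with probability tending to one. Moreover, $U_b$ is not $G$-invariant, because a proper left ideal contains no invertible element.

For $H\subset G$, let $Y(H)$ be the set of $q$-dimensional subspaces $U$ such that $\{h^{-1}U:h\in H\}$ has at most $k$ elements. We have shown the following.
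\begin{itemize}
\item[$(*)$] For all $m$ and $N$, if $h_1,\dots,h_N$ are independent with law $\mu^{*m}$, then a.s.\ $Y(\{h_1,\dots,h_N\})$ contains a non-invariant subspace.
\end{itemize}

Now take independent $h_1,h_2,\dots$ among whose laws each $\mu^{*m}$ occurs infinitely often. This sequence is a.s.\ Zariski dense in $G$. So every $U\in Y(\{h_1,h_2,\dots\})$ has a finite $G$-orbit, and it is invariant because $G$ is connected. The sets $Y(\{h_1,\dots,h_N\})$ are Zariski closed in the Grassmannian and decrease, so they stabilize. Hence, for some $N$, the set $Y(\{h_1,\dots,h_N\})$ consists of invariant subspaces with positive probability. Since $\mu$ has an atom at the identity, the laws of $h_1,\dots,h_N$ are absolutely continuous with respect to $\mu^{*m}$ for large $m$. This contradicts $(*)$.
\end{proof}

We measure the chain by the seminorm
$$
|x|_*=\max\{|e_iax|:\ i\in\cC,\ a\in\cA,\ \|a\|\le1\},\qquad \ell(x)=\log|x|_* .
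$$
Clearly $|x|_*\le C|x|$, and $|ax|_*\le\|a\||x|_*$ for $a\in\cA$.

\begin{lemma}\label{lem:algebra}
\begin{itemize}
\item[(a)] For every chain $(i_1,\dots,i_m)$ and all invertible $P_1,\dots,P_m\in\cA$,
$$
\sup_{\|a_j\|\le1,\ |w|\le1}|P_1a_1P_2\cdots a_{m-1}P_mw|_*\ge c\prod_{j=1}^m\|P_j^{(i_j)}\|,
$$
where $a_j\in\cA$ and $w\in\R^d$.
\item[(b)] For every invertible $P\in\cA$ and every $x\in\R^d$,
$$
\sup_{a\in\cA,\ \|a\|\le1}|Pax|_*\ge c\,|x|_*\,\|P\|^{1-d}\min_{i\in\cC}\|P^{(i)}\|^d .
$$
\end{itemize}
\end{lemma}
\begin{proof}
For every non-zero $p\in\cS_i$, the linear map $\cS_i\otimes\cS_i\to\cS_i$, $u\otimes v\mapsto upv$, is onto, since $\cS_i$ is simple. By compactness, it has a right inverse bounded uniformly over $\|p\|=1$. Thus, given $P$, there are boundedly many $u_l,v_l\in\cS_i$ of bounded norm such that
\begin{equation}\label{eq:Q}
Q:=\sum_lu_lPv_l=\|P^{(i)}\|e_i+y,\qquad y\in e_iJe_i,\quad\|y\|\le C\|P\|.
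\end{equation}

(a) Put $J^0=\cA$. Choose $k_1,\dots,k_m\ge0$ with the largest sum for which
$$
e_{i_1}J^{k_1}e_{i_2}J^{k_2}\cdots e_{i_m}J^{k_m}\ne0 .
$$
Fix $x_j\in J^{k_j}$ and $w_0\in\R^d$ with $z=e_{i_1}x_1\cdots e_{i_m}x_mw_0\ne0$. Let $Q_j$ and $y_j$ be given by \eqref{eq:Q} for $P_j$ and $i_j$. Since $y_jx_j\in e_{i_j}J^{k_j+1}$, maximality implies that
$$
Q_1x_1\cdots Q_mx_mw_0=z\prod_{j=1}^m\|P_j^{(i_j)}\|.
$$
The left hand side is a sum of boundedly many vectors $e_{i_1}uP_1a_1\cdots a_{m-1}P_mw$ with bounded $u$, $a_j$ and $w$. This proves (a).

(b) Choose $i\in\cC$ and $a$ with $\|a\|\le1$ and $|e_iax|=|x|_*$. Since $y^d=0$, the element $Q$ has an inverse in the algebra $e_i\cA e_i$, given by a finite geometric series. Its norm is at most $C\|P\|^{d-1}\|P^{(i)}\|^{-d}$. Hence
$$
|x|_*\le C\|P\|^{d-1}\|P^{(i)}\|^{-d}\,|Qax|,
$$
and $|Qax|$ is at most a constant times the supremum in (b).
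\end{proof}

\begin{lemma}\label{lem:limit}
For every $a>0$,
\begin{align}
\limsup_{n\to\infty}\ \sup_x\P_x\bigl(\ell(X_n)\le a\sqrt n\bigr)&\le F(a^{-2}),\label{eq:l1}\\
\limsup_{n\to\infty}\ \sup_{|x|_*>0}\P_x\bigl(\ell(X_n)\le\ell(x)-a\sqrt n\bigr)&\le Ce^{-ca^2}.\label{eq:l2}
\end{align}
Moreover, there is $C_1$ such that, for all large $n$,
\begin{equation}\label{eq:l3}
\P_x\bigl(\ell(X_k)\le C_1\sqrt n\bigr)\ge\frac12\quad\text{whenever }k\le n\text{ and }\ell(x)\le\sqrt n.
\end{equation}
\end{lemma}
\begin{proof}
Under $\P_x$, the vector $X_n$ has the law of $g_1\cdots g_nx$. We use the coupling of Lemma~\ref{lem:coupling} on $[0,2^j]$, where $n<2^j\le2n$. Below $o_P(\sqrt n)$ denotes a term which does not depend on $x$ and which, divided by $\sqrt n$, tends to zero in probability. By Lemma~\ref{lem:norm} and \eqref{eq:L},
\begin{equation}\label{eq:growth}
\max_{k\le n}\log\bigl(\|\Pi(0,k)\|(1+|B_{k+1}|)\bigr)\le2dD(n)+o_P(\sqrt n).
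\end{equation}
This yields \eqref{eq:l3}, because $g_1\cdots g_kx=\Pi(0,k)x+\sum_{l<k}\Pi(0,l)B_{l+1}$.

Fix $\delta>0$, and take $b$ and $\eta$ from Lemma~\ref{lem:escape}. Let $h_1,\dots,h_m$ be independent with law $\mu^{*b}$, and let $\Phi:\cB^m\to\R^d$ be multilinear. Write $\|\Phi\|_*$ for the supremum of $|\Phi|_*$ over the unit balls. Compose $\Phi$ with a linear form dominated by $|\cdot|_*$ at which this supremum is attained, and apply Lemma~\ref{lem:escape} to one argument after another. We get
\begin{equation}\label{eq:multi}
\P\bigl(|\Phi(h_1,\dots,h_m)|_*\ge\eta^m\|\Phi\|_*\bigr)\ge1-m\delta .
\end{equation}

Fix a chain $(i_1,\dots,i_m)$ and times $0=s_0<s_1<\dots<s_m\le1$. Put $t_j=\lfloor s_jn\rfloor$ and $h_j=g_{t_j-b+1}\cdots g_{t_j}$. Given all the other maps, $g_1\cdots g_nx$ is a multilinear function $\Phi$ of $h_1,\dots,h_m\in\cB$. By \eqref{eq:B}, we may evaluate $\Phi$ at $\left(\begin{smallmatrix}a_j&0\\0&0\end{smallmatrix}\right)$ for $j<m$ and at $\left(\begin{smallmatrix}0&w\\0&0\end{smallmatrix}\right)$ for $j=m$. Whatever $x$ is, the value is $P_1a_1\cdots a_{m-1}P_mw$ with $P_j=\Pi(t_{j-1},t_j-b)$. By Lemma~\ref{lem:algebra}(a), \eqref{eq:multi} and \eqref{eq:c1}, with probability at least $1-m\delta$,
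$$
\ell(g_1\cdots g_nx)\ge\sum_{j=1}^m\bigl(W_{i_j}(s_jn)-W_{i_j}(s_{j-1}n)\bigr)-o_P(\sqrt n).
$$
Apply this to a finite family of chains and rational times, let $n\to\infty$, and then let $\delta\to0$. As the family increases, the maximum of the sums increases to $\max_{s\le n}L(s)$. By scaling, this proves \eqref{eq:l1}.

For \eqref{eq:l2} we use the single block $h_1=g_{n-b+1}\cdots g_n$ and evaluate $\Phi$ at the matrices $\left(\begin{smallmatrix}a'&0\\0&0\end{smallmatrix}\right)$, $a'\in\cA$. The value is $\Pi(0,n-b)a'x$. By Lemma~\ref{lem:algebra}(b), \eqref{eq:multi}, \eqref{eq:c1} and \eqref{eq:growth}, with probability at least $1-\delta$,
$$
\ell(g_1\cdots g_nx)\ge\ell(x)-2d^2D(n)-o_P(\sqrt n).
$$
It remains to use the Gaussian tail of $D(1)$ and to let $\delta\to0$.
\end{proof}

\subsection{Transience for $\theta>1$.}
Put $\vartheta=\min\{\theta,2\}$. Let $M=2^k\ge2C_1$ be a large number, to be fixed below. For a large integer $j$ set
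$$
H=2^j,\qquad h=H/M,\qquad n=M^2H^2=M^4h^2 .
$$
We first show that, for $j\ge j_0(M)$ and $\ell(x)\ge H$,
\begin{equation}\label{eq:step}
\P_x\Bigl(\min_{t\le n}\ell(X_t)\le h\ \text{ or }\ \ell(X_n)\le2H\Bigr)\le CM^{1-\vartheta},
\end{equation}
where $C$ does not depend on $M$.

Apply the strong Markov property and \eqref{eq:l3} at the first time $t$ with $\ell(X_t)\le h$. This gives
$$
\P_x\Bigl(\min_{t\le n}\ell(X_t)\le h\Bigr)\le2\sum_{l=1}^{M^4}\P_x\bigl(\ell(X_{lh^2})\le C_1h\bigr).
$$
For $l\le M$ we use \eqref{eq:l2} with $a=M/(2\sqrt l)$. For $l>M$ we use \eqref{eq:l1} with $a=C_1/\sqrt l$. The event $\{\ell(X_n)\le2H\}$ is covered by \eqref{eq:l1} with $a=2/M$. As $j\to\infty$, the upper limit of the probability in \eqref{eq:step} is therefore, uniformly in $x$, at most
$$
CMe^{-cM}+C\sum_{l>M}l^{-\vartheta}+CM^{-2\vartheta}.
$$
This proves \eqref{eq:step}.

We now run the chain in stages. A stage of level $j$ starts from a point with $\ell(x)\ge2^j$. It ends after $n$ steps, or earlier as soon as $\ell(X_t)\le h$. Call the stage {\it fatal} if $\log(\|A_t^{-1}\|+|B_t|)>h/4$ for one of its steps. By \eqref{eq:moment}, this has probability at most $Cne^{-ch}$, which is less than $2^{-j}$ for large $j$. Since
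$$
|X_t|_*\ge\|A_t^{-1}\|^{-1}|X_{t-1}|_*-C|B_t|,
$$
we have $\ell(X_t)\ge h/2=2^{j-k-1}$ throughout a non-fatal stage, provided that $j$ is large. After a non-fatal stage we continue at level $j-k-1$ if the event in \eqref{eq:step} has occurred, and at level $j+1$ otherwise.

Put $\lambda=(\vartheta-1)/2$. Give level $j$ the weight $2^{-\lambda j}$, and give a fatal outcome the weight $1$. A stage of level $j$ multiplies the expected weight by at most
$$
2^{-\lambda}+CM^{1-\vartheta}(2M)^\lambda+2^{-j(1-\lambda)}.
$$
Fix first $M$ and then $j_0$ so that all the estimates above hold, and this number is at most some $\rho<1$, for all $j\ge j_0$.

Stop the procedure after a fatal stage or when the level falls below $j_0$. The weights form a supermartingale, and the weight at the moment of stopping is at least $2^{-\lambda j_0}$. So, starting from level $j$, the procedure stops with probability at most $2^{-\lambda(j-j_0)}$. If it never stops, then the weight tends to zero a.s., since $\rho<1$. In that case the levels tend to infinity, and so does $\ell(X_t)$. Hence
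$$
\P_x\bigl(\ell(X_t)\to\infty\bigr)\ge1-2^{-\lambda(j-j_0)}\quad\text{if }\ell(x)\ge2^j .
$$
By \eqref{eq:l1}, $\ell(X_t)\to\infty$ in probability for every starting point. The Markov property now shows that $\ell(X_t)\to\infty$ a.s. Since $|x|\ge c|x|_*$, the chain is transient.

Finally, $\E\tau=\int_0^\infty F(t)\,dt$ is infinite exactly when $\theta\le1$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Proofs of Theorem~\ref{thm:explicit} and Corollary~\ref{cor:plane}.}
In case (a), $L$ is a non-degenerate Brownian motion, so $\E\tau=\infty$.

In case (b) we have $L=\max\{W_1,W_2\}$. We put
$$
q=(1-W_1)(1-W_2),\qquad\varkappa=\Sigma_{12}.
$$
In case (c) let $U=W_1-W_2$ and $Y(t)=\max_{s\le t}U(s)-U(t)$. Then $L=W_1+Y$. We put
$$
q=(1-W_1)^2-Y^2=(1-L)(1-L+2Y),\qquad\varkappa=2\Sigma_{12}-\Sigma_{22}.
$$
The running maximum of $U$ increases only when $Y=0$. By It\^o's formula, $Y^2(t)-t\,{\rm Var}\,U(1)$ is a martingale. Note that $\varkappa=\Sigma_{11}-{\rm Var}\,U(1)$.

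In both cases $q(t)-\varkappa t$ is a martingale, $q(0)=1$, $q\ge0$ on $[0,\tau]$, and $q(\tau)=0$. Therefore
$$
0\le\E q(\tau\wedge t)=1+\varkappa\E[\tau\wedge t].
$$
If $\varkappa<0$, this gives $\E\tau\le1/|\varkappa|$. Conversely, let $\E\tau<\infty$. Then $\E D(\tau)^2<\infty$ by Doob's inequality, and $q(\tau\wedge t)\le C(1+D(\tau)^2)$. Letting $t\to\infty$, we get $0=1+\varkappa\E\tau$, so $\varkappa<0$. Thus $\E\tau=\infty$ if and only if $\varkappa\ge0$, and Theorem~\ref{thm:explicit} follows from Theorem~\ref{thm:main}.

We turn to the corollary. Conditions \eqref{eq:critical} and (N) hold because the $Y_i$ are centred and non-constant. If the characters $a_1$ and $a_2$ agree on $G^0$, then $Y_1=Y_2$. Both inequalities of the corollary then hold, and the chain is recurrent by Theorem~\ref{thm:explicit}(a).

Otherwise $\cC=\{1,2\}$. By Wald's identity, $\Sigma$ is a positive multiple of the covariance matrix of $(Y_1,Y_2)$. Complete reducibility is the same for a group and for a subgroup of finite index. So, if the matrices are simultaneously diagonalizable, then $J=0$ and we are in case (b). If they are not, then $\cA$ is the algebra of all upper triangular matrices, and we are in case (c).\qed

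\end{document}
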